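\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks

\def\dd{{\mathbb D}}
\def\T{{\mathbb T}}
\def\zz{{\mathbb Z}}
\def\nn{{\mathbb N}}
\def\cd{{\mathcal D}}
\def\cs{{\mathcal S}}
\def\cz{{\mathcal Z}}
\def\ls{\lesssim}
\def\gs{\gtrsim}
\def\af{AF^s_{p,q}(\dd)}
\DeclareMathOperator{\ca}{cap}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Zero Sets of Analytic Triebel-Lizorkin Spaces]
{Zero Sets of Dirichlet Spaces and Analytic Triebel-Lizorkin Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
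This article characterizes the boundary zero sets and the zero sequences of
the analytic Triebel-Lizorkin space $AF^s_{p,q}(\mathbb D)$, where
$1<p<\infty$, $0<s\le1/p$ and $0<q\le\infty$, by a packing condition on dyadic
arcs. In particular, the sets of uniqueness and the zero sequences of the
Dirichlet space are determined, which answers two problems going back to
Carleson. The condition does not involve $q$, so that Hardy-Sobolev spaces and
analytic Besov spaces have the same zero sets. For the Dirichlet space and its
standard weighted versions, the condition is further reduced to the
boundedness of one explicit scalar recursion.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

The zeros of functions in the Hardy spaces of the unit disc $\dd$ have been
understood for a century. A sequence in $\dd$ is a zero sequence if and only if
it satisfies the Blaschke condition, and a subset of the unit circle $\T$ is a
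boundary zero set if and only if it has length zero (see, for example,
\cite{duren}). The answer is also known for analytic functions which are
H\"older continuous up to the boundary. By Carleson \cite{c52a} and Taylor and
Williams \cite{tw71}, one then has to add the integrability on $\T$ of the
logarithm of the distance to the zero set.

The Dirichlet space, which consists of the analytic functions with
$\int_\dd|f'|^2\,dA<\infty$, lies between these two classes. Its functions
have radial limits outside a set of logarithmic capacity zero (Beurling
\cite{b40}). A set $E\subset\T$ is called a \emph{set of uniqueness} if only the
zero function vanishes quasi-everywhere on $E$. In 1952, Carleson \cite{c52a}
showed that closed sets of capacity zero are not sets of uniqueness (see also
Brown and Cohn \cite{bc85}), while some closed sets of length zero are. Maz'ya
and Havin \cite{mh73} found a more general sufficient condition for uniqueness
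in terms of local capacities, and Malliavin \cite{m77} gave a criterion of an
implicit nature. A geometric characterization has remained an open problem; see
\cite[Chapter 4]{ekmr}.

On the other hand, the study of the zero sequences of the Dirichlet space was
also begun by Carleson \cite{c52b}. Shapiro and Shields \cite{ss62} proved that
$\sum_k1/\log\frac e{1-|z_k|}<\infty$ is sufficient, and Nagel, Rudin and
Shapiro \cite{nrs82} proved that no weaker condition on the moduli is. The
arguments of the zeros therefore matter: Caughran \cite{cau69} found a Blaschke
sequence converging to a single point which is not a zero sequence. Further
necessary or sufficient conditions, some of them for weighted spaces, are due to
Bogdan \cite{bog96}, Richter, Ross and Sundberg \cite{rrs04}, Pau and Pel\'aez
\cite{pp11}, and Kellay and Mashreghi \cite{km12}. To the best of our knowledge,
apart from reformulations in terms of Gram determinants or of auxiliary outer
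functions, no necessary and sufficient condition was known.

Our aim is to solve both problems, for a whole scale of spaces which also
contains the analytic Besov spaces and the Hardy-Sobolev spaces. For zero
sequences of the Dirichlet space, the answer is as follows. Let $n_I$ be the
number of points of the sequence in the Whitney box over the dyadic arc $I$, and
let $I_+$ and $I_-$ be the halves of $I$. Put $v_I:=0$ on the $k$-th generation
of arcs and compute upwards by
$$1+v_I=2^{n_I}\sqrt{(1+2v_{I_+})(1+2v_{I_-})}.$$
Then the sequence is a zero sequence if and only if $v_\T$ stays bounded as
$k\to\infty$.

We now fix the setting. Let $m$ be the normalized arc length on $\T$ and
$|I|:=m(I)$. Everywhere below,
\begin{equation}\label{range}
p\in(1,\infty),\quad s\in(0,1/p],\quad q\in(0,\infty]\quad\text{and}\quad
\beta:=1-sp\in[0,1).
\end{equation}

\begin{definition}\label{d-space}
For an analytic function $f$ on $\dd$ and $\xi\in\T$, let
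$$Rf(\xi):=\left\{\int_0^1\left[(1-r)^{1-s}|f'(r\xi)|\right]^q
\frac{dr}{1-r}\right\}^{1/q},$$
with a supremum over $r$ when $q=\infty$. The \emph{analytic Triebel-Lizorkin
space} $\af$ consists of all $f$ with $Rf\in L^p(\T)$.
\end{definition}

\begin{remark}\label{r-space}
(i) When $q=p$, this is the analytic Besov space $AB^s_p(\dd)$, given by
$\int_\dd|f'(z)|^p(1-|z|)^{p-1-sp}\,dA(z)<\infty$.

(ii) When $q=2$, this is the Hardy-Sobolev space $H^p_s(\dd)$; see
\cite{o83,ab88}.

(iii) When $p=q=2$, this is the weighted Dirichlet space $D_s$ of all
$\sum_ka_kz^k$ with $\sum_k(k+1)^{2s}|a_k|^2<\infty$. The classical Dirichlet
space is $D_{1/2}$.
\end{remark}

Let $\cd$ be the set of all \emph{dyadic arcs}
$\{e^{2\pi it}:\ l2^{-k}\le t<(l+1)2^{-k}\}$, where $k\ge0$ and $0\le l<2^k$.
The letters $I,J,K$ always denote dyadic arcs, and $\subset$ allows equality.
For $I\in\cd$ with center $\xi_I$, let
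$$W(I):=\{r\xi:\ \xi\in I,\ |I|/2<1-r\le|I|\}\quad\text{and}\quad
z_I:=(1-|I|)\xi_I\in W(I).$$
The \emph{Whitney boxes} $W(I)$ form a partition of $\dd$.

\begin{definition}\label{d-cap}
Let $\cs\subset\cd$, $E\subset\T$ and $I\in\cd$. A nonnegative sequence
$\{a_J\}_{J\subset I}$ is \emph{admissible} if
$$\sum_{J:\ K\subset J\subset I}a_J\ge1\quad\text{and}\quad
\sum_{J:\ \xi\in J\subset I}a_J\ge1$$
for all $K\in\cs$ with $K\subset I$ and all $\xi\in E\cap I$. Its \emph{energy}
is $\sum_{J\subset I}(|J|/|I|)^\beta a_J^p$. The \emph{relative capacity}
$\ca_I(\cs,E)$ is the infimum of the energies of admissible sequences. A set $E$
is \emph{null} if $\ca_\T(\emptyset,E)=0$, and \emph{quasi-everywhere} means
outside a null set.
\end{definition}

\begin{remark}\label{r-cap}
(i) The quantity $\ca_I(\cs,E)$ increases with $\cs$ and $E$. It is at most $1$,
and it equals $1$ when $I\in\cs$.

(ii) A set is null if and only if $\sum_{J\ni\xi}a_J=\infty$ on it for some
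nonnegative sequence $a$ of finite energy. To obtain $a$, add admissible
sequences with rapidly decreasing energies; for the converse, consider
$\varepsilon a$. In particular, removing a null set from $E$ does not change
$\ca_I(\cs,E)$.

(iii) The null sets are the sets of zero $(s,p)$-Bessel capacity, that is, of
zero logarithmic capacity when $p=2$ and $s=1/2$; see \cite{bp92,arsw14}. Thus
``quasi-everywhere'' has its classical meaning.
\end{remark}

\begin{definition}\label{d-zero}
Let $Z$ be a sequence in $\dd$, possibly finite or empty and with repetitions
allowed, which has no accumulation point in $\dd$. Let $E$ be an arbitrary subset
of $\T$. We call $(Z,E)$ a \emph{zero pair} for $\af$ if some
$f\in\af\setminus\{0\}$ vanishes on $Z$, with at least the given multiplicities,
and has radial limit $0$ quasi-everywhere on $E$.
\end{definition}

So $E$ is a set of uniqueness exactly when $(\emptyset,E)$ is not a zero pair.

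The rest of the article is arranged in the following way.

In Section \ref{s2}, we characterize the zero pairs of $\af$ by a Carleson
packing condition with an exceptional family of arcs (see Theorem \ref{t-main}
below). As a consequence, they do not depend on $q$ (see Corollary \ref{c-q}).
The main point of the necessity is that a suitable function of the ratio between
the local smoothness of $f$ and the modulus of its outer factor is
superharmonic (see Lemma \ref{l-super}). For the sufficiency, we exponentiate a
sum of Cauchy kernels whose coefficients are powers of relative capacities.
Outer functions built from the geometry of a set go back to \cite{c52a}, and the
passage between dyadic data and analytic Besov functions is familiar from
\cite{ars02,boe02}. The two arguments which remove the dependence on $q$ adapt
ideas used for capacities by Hedberg and Wolff \cite{hw83} and Netrusov
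\cite{n89}.

In Section \ref{s3}, we reduce the criterion for the spaces $D_s$ to the
recursion displayed above (see Theorem \ref{t-rec}).

In Section \ref{s4}, as an application of both theorems, we construct a closed
set of uniqueness for the Dirichlet space whose relative capacities are summable
with respect to length. Thus the exceptional family in Theorem \ref{t-main}
cannot be dispensed with.

We close this section with some conventions. We write $A\ls B$ if $A\le CB$ for a
positive constant $C$ independent of the arcs and points involved, and $A\sim B$
if $A\ls B\ls A$. The halves of $I$ are $I_\pm$, and $\chi_I$ is its
characteristic function. We write $K'\approx K$ if $|K'|=|K|$ and the closures of
$K$ and $K'$ meet, and we put $3K:=\bigcup_{K'\approx K}K'$. The Poisson integral
of $h$ is $P[h]$ and its Hardy-Littlewood maximal function is $\mathcal Mh$.

\section{The packing characterization}\label{s2}

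In this section, we state and prove the main result of the article. Fix $(Z,E)$
as in Definition \ref{d-zero}. Let $n_I$ be the number of points of $Z$ in
$W(I)$, counted with multiplicity, and let $\cz:=\{I\in\cd:\ n_I\ge1\}$.

\begin{definition}\label{d-pack}
For $\cs\subset\cd$ and $I\in\cd$, let
$$L_I(\cs):=\frac1{|I|}\sum_{J\subset I}|J|
\left\{n_J+[\ca_J(\cs,E)]^{1/(p-1)}\right\}\in[0,\infty].$$
For $M\in(0,\infty)$, let $\cs_M^0:=\cz$ and
$\cs_M^{k+1}:=\cz\cup\{I\in\cd:\ L_I(\cs_M^k)>M\}$ for all $k\ge0$.
\end{definition}

\begin{theorem}\label{t-main}
Let $p,s,q$ be as in \eqref{range}. There exists $M_0$, depending only on $s$ and
$p$, such that, for each $M\ge M_0$ and each $(Z,E)$, the following are
equivalent:
\begin{enumerate}
\item[{\rm(i)}] $(Z,E)$ is a zero pair for $\af$;
\item[{\rm(ii)}] there exists a family $\cs$ with $\cz\subset\cs\subset\cd$ such
that
$$L_\T(\cs)<\infty\quad\text{and}\quad\sup_{I\notin\cs}L_I(\cs)<\infty;$$
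\item[{\rm(iii)}] $\sup_{k\ge0}L_\T(\cs_M^k)<\infty$;
\item[{\rm(iv)}] there exists a bounded function in
$\bigcap_{0<\rho\le\infty}AF^s_{p,\rho}(\dd)$ whose zero sequence is exactly $Z$
and which has radial limit $0$ quasi-everywhere on $E$.
\end{enumerate}
\end{theorem}

The next conclusion is immediate from Theorem \ref{t-main} and Remark
\ref{r-space}.

\begin{corollary}\label{c-q}
The zero sequences and the sets of uniqueness of $\af$ do not depend on $q$. In
particular, they are the same for $H^p_s(\dd)$ and $AB^s_p(\dd)$.
\end{corollary}

\begin{remark}\label{r-main}
(i) Condition (iii) involves no unknown object. One adds to the given set all
arcs on which the packing bound $M$ fails, recomputes the capacities, and repeats.

(ii) If $Z=\emptyset$ and $E$ is null, then (ii) holds with $\cs=\emptyset$. This
goes back to \cite{c52a,bc85} for the Dirichlet space.

(iii) Let $\cs$ consist of all arcs which meet $E$ or contain an arc of $\cz$.
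Then $L_I(\cs)=0$ for $I\notin\cs$, and the condition in (ii) reduces to the
Blaschke condition and $\sum_{J\in\cs}|J|<\infty$. This is the dyadic form of the
sufficient condition of \cite{c52a,tw71}.
\end{remark}

To prove Theorem \ref{t-main}, we need several lemmas. The first one collects two
standard facts on trees (compare \cite{arsw14}). For $t\ge0$, let
$$\Phi(t):=\min_{0\le x\le1}\left[x^p+(1-x)^pt\right].$$
The function $\Phi$ is continuous and increasing. The minimum is attained only at
$x=t^{1/(p-1)}/(1+t^{1/(p-1)})$, and for this $x$ we have
\begin{equation}\label{phi}
\Phi(t)=x^{p-1}=(1-x)^{p-1}t.
\end{equation}
When $t\le2$, this $x$ is at most a number $x_*<1$ which depends only on $p$.

\begin{lemma}\label{l-tree}
{\rm(i)} If $I\notin\cs$, then
$$\ca_I(\cs,E)=\Phi\left(2^{-\beta}[\ca_{I_+}(\cs,E)+\ca_{I_-}(\cs,E)]\right).$$

{\rm(ii)} For quasi-every $\xi\in E$, we have
$\sum_{J\ni\xi}[\ca_J(\emptyset,E)]^{1/(p-1)}=\infty$.
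\end{lemma}

\begin{proof}
A sequence with $a_I<1$ is admissible if and only if
$\{a_J/(1-a_I)\}_{J\subset I_\pm}$ are admissible for $I_\pm$. A sequence with
$a_I\ge1$ has energy at least $1$. This proves (i).

For (ii), let $x_J:=[\ca_J(\emptyset,E)]^{1/(p-1)}\le x_*$ and let
$\{a^k\}_{k\ge1}$ be a minimizing sequence for $\ca_\T(\emptyset,E)$. Admissible
sequences form a convex set. Hence, by uniform convexity, $a^k$ converges in the
weighted $\ell^p$-norm to some $a$. The proof of (i) shows that $a^k_\T\to x_\T$
and that the rescaled restrictions of $a^k$ are minimizing for the two halves. By
induction,
$$a_J=x_J\prod_{K\supsetneq J}(1-x_K),\quad\text{and hence}\quad
\sum_{J\ni\xi}a_J=1-\prod_{J\ni\xi}(1-x_J).$$
After passing to a subsequence, $\sum_k|a^k-a|$ has finite energy. By Remark
\ref{r-cap}(ii), $\sum_{J\ni\xi}a_J^k\to\sum_{J\ni\xi}a_J$ quasi-everywhere. Thus
$\prod_{J\ni\xi}(1-x_J)=0$ quasi-everywhere on $E$. Since $x_J\le x_*<1$, this
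gives (ii).
\end{proof}

The next four lemmas concern the necessity. In them we fix
$f\in\af\setminus\{0\}$ and let
$$o_I:=\sup_{z,w\in\overline{W(I)}}|f(z)-f(w)|\quad\text{and}\quad
g(\xi):=1+\sup_{I\ni\xi}|I|^{-s}o_I,\quad\xi\in\T.$$

\begin{lemma}\label{l-g}
We have $g\in L^p(\T)$ and $f\in H^p(\dd)$.
\end{lemma}

\begin{proof}
Let $\rho:=\min\{1,q\}$. A point $z$ of the convex hull of $\overline{W(I)}$
satisfies $1-|z|\ge|I|/2$ and $|z-\xi_I|\ls|I|$. We apply the sub-mean value
inequality to $|f'|^\rho$ on the disc of center $z$ and radius $|I|/4$, and then
the H\"older inequality in the radial variable. This gives
$$\left[|I|^{1-s}|f'(z)|\right]^\rho\ls\inf_I\mathcal M\left([Rf]^\rho\right).$$
So $g\ls1+[\mathcal M([Rf]^\rho)]^{1/\rho}$, which is in $L^p(\T)$ because
$p>\rho$.

The closures of the boxes $W(J)$ and $W(J_\pm)$ meet. Therefore
$|f(r\xi)-f(0)|\le\sum_{J\ni\xi}o_J\ls g(\xi)$, and $f\in H^p(\dd)$.
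\end{proof}

By the canonical factorization (see \cite[Chapter 2]{duren}), $\log|f|\in L^1(\T)$
and the harmonic function $u:=P[\log|f|]$ satisfies
\begin{equation}\label{jensen}
\log|f(z)|+\sum_{w:\ f(w)=0}\Gamma(z,w)\le u(z)\quad\text{if }f(z)\ne0,
\end{equation}
where $\Gamma(z,w):=\log\left|\frac{1-\overline wz}{z-w}\right|$ and zeros are
counted with multiplicity. We also note that
\begin{equation}\label{green}
\Gamma(z_I,w)\ge\frac{(1-|z_I|^2)(1-|w|^2)}{2|1-\overline wz_I|^2}
\gs\frac{|J|}{|I|}\quad\text{if }w\in W(J)\text{ and }J\subset I.
\end{equation}
Now define
$$G:=P[g^p]\quad\text{and}\quad\Theta(z):=(1-|z|^2)^{sp}\,G(z)\,e^{-pu(z)}.$$
In Lemmas \ref{l-local}, \ref{l-super} and \ref{l-capest}, all constants depend
only on $s$ and $p$.

\begin{lemma}\label{l-local}
There exists $\varepsilon\in(0,1)$ such that the following hold.
\begin{enumerate}
\item[{\rm(i)}] $(1-|z|^2)|\nabla u(z)|\ls\log(e+\Theta(z))$ for all $z\in\dd$.
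\item[{\rm(ii)}] If $\Theta(z_I)\le\varepsilon$, then $|f(z_I)|\ge e^{u(z_I)}/2$
and $f$ has no zero in $W(I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z\in W(I)$, and let $\xi\in\T$ satisfy $g(\xi)<\infty$. Let $K$ be the
smallest arc with $K\supset I$ and $\xi\in3K$, say $\xi\in K'\approx K$. Then
$|K|\ls|\xi-z|$. The closures of $W(K)$ and $W(K')$ meet, and
$\inf_Ig\ls G(z)^{1/p}$. Hence
$$|f(\xi)-f(z)|\le\sum_{I\subset J\subset K}o_J+\sum_{\xi\in J\subset K'}o_J
\ls|\xi-z|^s\left[G(z)^{1/p}+g(\xi)\right].$$
Since $s<1$, we have $P[|\cdot-z|^s](z)\ls(1-|z|)^s$. Also $P[g]\le G^{1/p}$. The
Cauchy-Schwarz inequality now yields
\begin{equation}\label{garsia}
P\left[|f-f(z)|^{1/2}\right](z)\ls e^{u(z)/2}\,\Theta(z)^{1/(2p)}.
\end{equation}

The gradient of the Poisson kernel has modulus $2/(1-|z|^2)$ times the kernel,
and $P[\log|f|-u(z)](z)=0$. Therefore, by the Jensen inequality,
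\begin{align*}
(1-|z|^2)|\nabla u(z)|&\le4P\left[\log^+\left(|f|e^{-u(z)}\right)\right](z)\\
&\le8\log\left(1+e^{-u(z)/2}P\left[|f|^{1/2}\right](z)\right).
\end{align*}
Together with \eqref{garsia} and $|f(z)|\le e^{u(z)}$, this proves (i).

Again by the Jensen inequality and \eqref{garsia},
$$e^{u(z)/2}\le P\left[|f|^{1/2}\right](z)
\le|f(z)|^{1/2}+Ce^{u(z)/2}\Theta(z)^{1/(2p)}.$$
Moreover, $o_I\le|I|^s\inf_Ig\ls e^{u(z_I)}\Theta(z_I)^{1/p}$. Thus, if
$\Theta(z_I)\le\varepsilon$ and $\varepsilon$ is small, then
$|f(z_I)|\ge e^{u(z_I)}/2>o_I$. This proves (ii).
\end{proof}

The following lemma is the key step of the necessity.

\begin{lemma}\label{l-super}
For all $I\in\cd$,
$$\frac1{|I|}\sum_{J\subset I}|J|\min\{1,\Theta(z_J)\}^{1/(p-1)}
\ls\log(e+\Theta(z_I)).$$
\end{lemma}

\begin{proof}
Let $\vartheta:=\log\Theta$, $d(z):=1-|z|^2$ and $t^+:=\max\{t,0\}$. Since $G$ is
positive and harmonic, $\Delta\log G\le0$ and $|\nabla\log G|\le2/d$. Since
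$\Delta\log d=-4/d^2$ and $u$ is harmonic, Lemma \ref{l-local}(i) gives
\begin{equation}\label{theta}
\Delta\vartheta\le-\frac{4sp}{d^2}\quad\text{and}\quad
|\nabla\vartheta|\le C_1\frac{1+\vartheta^+}d.
\end{equation}
Let $\alpha:=\min\{2sp/C_1^2,\,1/(p-1)\}$. Define $\psi\in C^2(\mathbb R)$ by
$$\psi(-\infty)=0\quad\text{and}\quad
\psi'(t)=\exp\left(\frac{\alpha t}{1+t^+}\right).$$
Then
$$0<\psi(t)\ls1+t^+,\qquad\psi'(t)\ge e^{\alpha\min\{t,0\}},\qquad
\psi''(t)=\frac{\alpha\psi'(t)}{(1+t^+)^2}.$$
By \eqref{theta}, the positive function $V:=\psi(\vartheta)$ satisfies
$$-\Delta V=-\psi'(\vartheta)\Delta\vartheta-\psi''(\vartheta)|\nabla\vartheta|^2
\ge\frac{2sp\,\psi'(\vartheta)}{d^2}\ge\frac{2sp\min\{1,\Theta\}^\alpha}{d^2}.$$
A positive superharmonic function dominates the Green potential of its Riesz
measure. Hence
$$\int_\dd\Gamma(z_I,w)\frac{\min\{1,\Theta(w)\}^\alpha}{d(w)^2}\,dA(w)
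\ls V(z_I)\ls\log(e+\Theta(z_I)).$$
By \eqref{theta}, the gradient of $\min\{\vartheta,0\}$ is at most $C_1/d$, so
$\min\{1,\Theta\}\sim\min\{1,\Theta(z_J)\}$ on $W(J)$. Also
$\int_{W(J)}d^{-2}\,dA\sim1$. The lemma now follows from \eqref{green} and
$\alpha\le1/(p-1)$.
\end{proof}

\begin{lemma}\label{l-capest}
Let $\cs_f:=\{J\in\cd:\ \Theta(z_J)>\varepsilon\}$, with $\varepsilon$ as in Lemma
\ref{l-local}. If $f$ has radial limit $0$ quasi-everywhere on $E$, then
$$\ca_I(\cs_f,E)\ls\min\{1,\Theta(z_I)\}\quad\text{for all }I\in\cd.$$
\end{lemma}

\begin{proof}
By Remark \ref{r-cap}, we may assume that the radial limit is $0$ at every point
of $E$ and that $\Theta(z_I)\le\varepsilon'$, where the constant
$\varepsilon'\le\varepsilon$ is chosen below. Let $U:=e^{u(z_I)}$. Then
$|f(z_I)|\ge U/2$ and
\begin{equation}\label{mass}
\int_{3I}g^p\,dm\ls|I|\,G(z_I)\ls|I|^\beta U^p\Theta(z_I).
\end{equation}
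We construct two sequences of energy $\ls\Theta(z_I)$ whose sum is admissible.

\emph{Step 1)} We treat the points $\xi\in E\cap I$ and the arcs $J\subset I$ with
$|f(z_J)|\le U/4$. Let $\mathcal C$ be the chain of all $K\subset I$ which contain
such a point or such an arc. Then $\sum_{K\in\mathcal C}o_K\ge U/4$.

For $k\in\zz$, let $\mathcal P_k$ be the set of maximal arcs $K\subset I$ with
$\inf_Kg>2^k$, and put
$$b_K:=|K|^s\sum_{k:\ K\in\mathcal P_k}2^k.$$
The arcs $K\in\mathcal C$ with $2^k<\inf_Kg\le2^{k+1}$, if there are any, lie in
a single arc $K_k\in\mathcal P_k\cap\mathcal C$. The sum of $o_K$ over them is
$\ls2^k|K_k|^s$. Summing over $k$, we get $\sum_{K\in\mathcal C}b_K\gs U$. On the
other hand,
$$\sum_{K\subset I}|K|^\beta b_K^p\ls\sum_{k\in\zz}2^{kp}
\sum_{K\in\mathcal P_k}|K|\le\sum_{k\in\zz}2^{kp}\,m(I\cap\{g>2^k\})
\ls\int_Ig^p\,dm.$$
By \eqref{mass}, a fixed multiple of $b/U$ has energy $\ls\Theta(z_I)$ and has sum
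at least $1$ along each of these chains.

\emph{Step 2)} We treat the arcs $J\in\cs_f$ with $J\subset I$ and
$|f(z_J)|>U/4$. For them $e^{u(z_J)}>U/4$, and so $|J|^{sp}G(z_J)\gs U^p$. Outside
$3I$, the Poisson kernel at $z_J$ is at most a constant times that at $z_I$. Thus
$$G(z_J)\ls G(z_I)+\sum_{J\subset K\subset I}\frac{|J|}{|K|^2}\int_{3K}g^p\,dm,$$
and therefore
$$U^p\ls U^p\Theta(z_I)+\sum_{J\subset K\subset I}
\left(\frac{|J|}{|K|}\right)^{1+sp}|K|^{-\beta}\int_{3K}g^p\,dm.$$
We choose $\varepsilon'$ so small that the first term can be absorbed. Then there
exist $K$ and $K'$ with $J\subset K\subset I$, $K'\approx K$ and
\begin{equation}\label{heavy}
\int_{K'}g^p\,dm\ge c\,U^p|K'|^\beta,
\end{equation}
where $c$ is a positive constant.

Let $\mathcal K$ be the set of maximal arcs $K'\subset3I$ with $|K'|\le|I|$ which
satisfy \eqref{heavy}. For $K\subset I$, put $a_K:=1$ if $K\approx K'$ for some
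$K'\in\mathcal K$, and $a_K:=0$ otherwise. Each arc $J$ of this step lies in an
arc $K$ with $a_K=1$. Since the arcs of $\mathcal K$ are disjoint, \eqref{heavy}
and \eqref{mass} show that the energy of $a$ is at most
$$3|I|^{-\beta}\sum_{K'\in\mathcal K}|K'|^\beta\ls\Theta(z_I).$$
This proves Lemma \ref{l-capest}.
\end{proof}

We turn to the sufficiency. It is convenient to isolate the properties of the
capacities that are used.

\begin{definition}\label{d-system}
A \emph{capacitary system} for $(Z,E)$ consists of a family $\cs\supset\cz$ of
dyadic arcs and numbers $c_I\in[\ca_I(\emptyset,E),1]$, $I\in\cd$, such that
\begin{enumerate}
\item[(C1)] $c_I=1$ for $I\in\cs$, and $c_I=\Phi(2^{-\beta}[c_{I_+}+c_{I_-}])$ for
$I\notin\cs$;
\item[(C2)] with $x_I:=c_I^{1/(p-1)}$ and
$L_I:=|I|^{-1}\sum_{J\subset I}|J|(n_J+x_J)$, there exists $M<\infty$ such that
$L_\T\le M$ and $L_I\le M$ for all $I\notin\cs$.
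\end{enumerate}
\end{definition}

For a nonnegative sequence $a=\{a_I\}_{I\in\cd}$ and $\rho\in(0,\infty]$, we use
the quasi-norm of Frazier and Jawerth \cite{fj90}, in the form
$$\|a\|_\rho:=\left\|\left\{\sum_{I\in\cd}\left(|I|^{-s}a_I\right)^\rho\chi_I
\right\}^{1/\rho}\right\|_{L^p(\T)}.$$
It decreases as $\rho$ increases, and $\|a\|_p^p=\sum_I|I|^\beta a_I^p$. From now
on, constants may also depend on $M$ and $\rho$.

\begin{lemma}\label{l-seq}
Let a capacitary system be given, and let $X_I:=\sum_{J\supsetneq I}x_J$. There
exists $A\in(0,\infty)$, depending only on $p$, such that
\begin{enumerate}
\item[{\rm(i)}] the numbers $\nu_I:=|I|^\beta c_Ie^{-(p-1)AX_I}$ satisfy
$\nu_{I_+}+\nu_{I_-}\le e^{-x_I}\nu_I$;
\item[{\rm(ii)}] $\|\{e^{-(A+1)X_I}L_I\}_{I\in\cd}\|_\rho<\infty$ for every
$\rho\in(0,\infty]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $A_0\ge1$ with $e^{-A_0x}\le(1-x)^{p-1}$ on $[0,x_*]$. Then
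$$e^{-A_0x_I}2^{-\beta}(c_{I_+}+c_{I_-})\le c_I\quad\text{for all }I.$$
For $I\notin\cs$ this follows from (C1) and \eqref{phi}, and for $I\in\cs$ from
$2/e\le1$. Hence (i) holds with $A:=(A_0+1)/(p-1)$.

We prove (ii) in three steps, with the help of the sequences
$$y_I:=x_Ie^{-AX_I}=\left(|I|^{-\beta}\nu_I\right)^{1/(p-1)}\quad\text{and}\quad
Y_I:=\frac1{|I|}\sum_{J\subset I}|J|y_J.$$

\emph{Step 1)} We show that $\|y\|_\theta<\infty$ for all $\theta\in(0,p-1]$. By
(i) and telescoping,
\begin{equation}\label{energy}
\|y\|_p^p=\sum_I\nu_Iy_I\le\sum_I\nu_Ix_I
\ls\sum_I(\nu_I-\nu_{I_+}-\nu_{I_-})\le\nu_\T\le1.
\end{equation}
Let $\gamma:=\theta/(p-1)\le1$ and
$\lambda_I:=(|I|^{-s}y_I)^\theta=|I|^{s\gamma}(\nu_I/|I|)^\gamma$. By (i) and the
concavity of $t^\gamma$,
$$\sum_{J\subset I,\ |J|=2^{-k}|I|}|J|\lambda_J\le2^{-ks\gamma}|I|\lambda_I,
\quad\text{and so}\quad\sum_{J\subset I}|J|\lambda_J\ls|I|\lambda_I.$$
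We now use a standard duality argument (compare \cite{cov04}). Let
$\lambda^*:=\sup_I\lambda_I\chi_I$, let $h\ge0$, and let $h_J$ be the average of
$h$ on $J$. Grouping the arcs with $h_J>t$ under the maximal ones, we find
\begin{align*}
\int_\T h\sum_J\lambda_J\chi_J\,dm&=\int_0^\infty\sum_{J:\ h_J>t}|J|\lambda_J\,dt\\
&\ls\int_0^\infty\int_{\{\mathcal Mh>t\}}\lambda^*\,dm\,dt
=\int_\T\lambda^*\,\mathcal Mh\,dm.
\end{align*}
Since $p/\theta\in(1,\infty)$, duality and the maximal theorem give
$\|y\|_\theta\ls\|y\|_\infty\le\|y\|_p\ls1$.

\emph{Step 2)} We show that $\|Y\|_\rho<\infty$ for all $\rho\in(0,\infty)$, and
hence also for $\rho=\infty$. Write $Y=\sum_{k\ge0}Y^k$, where $Y_I^k$ is the mean
of $y_J$ over the $2^k$ arcs $J\subset I$ with $|J|=2^{-k}|I|$. Since
$\nu_J\le\nu_I$ for $J\subset I$, we have $Y_I^k\le2^{k\beta/(p-1)}y_I$. By
convexity and \eqref{energy},
$$\|Y^k\|_\infty^p\le\|Y^k\|_p^p\le2^{-k(1-\beta)}\|y\|_p^p\ls2^{-ksp}.$$
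Thus, for $\theta<\min\{\rho,p-1\}$, the H\"older inequality and Step 1 give
$$\|Y^k\|_\rho\le\|Y^k\|_\theta^{\theta/\rho}\|Y^k\|_\infty^{1-\theta/\rho}
\le C_\theta\,2^{k\left[\frac{\beta\theta}{(p-1)\rho}
-s\left(1-\frac\theta\rho\right)\right]}.$$
For small $\theta$ this decays geometrically in $k$, so $\|Y\|_\rho<\infty$.

\emph{Step 3)} We show that
\begin{equation}\label{LY}
L_I\ls e^{(A+1)X_I}Y_I\quad\text{for all }I\in\cd.
\end{equation}
Let $I\in\cs$. Let $K\supset I$ be the smallest arc which equals $\T$ or is not in
$\cs$, and write $|K|=2^k|I|$. At least $k-1$ strict ancestors of $I$ lie in
$\cs$, so $X_I\ge k-1$. Hence $L_I\le2^kL_K\le2Me^{X_I}$. Since
$Y_I\ge y_I=e^{-AX_I}$, we obtain \eqref{LY}.

Now let $I\notin\cs$. Let $\mathcal J$ be the set of maximal arcs $J\subset I$
with $\sum_{J\subset K\subset I}x_K\ge1$. Let $\mathcal U$ be the set of arcs
$K\subset I$ which are not strictly contained in an arc of $\mathcal J$. Then
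$X_K<X_I+1$ on $\mathcal U$, and $\sum_{K\in\mathcal U}x_K\chi_K\ge1$ on the union
of the arcs of $\mathcal J$.

An arc $K\in\mathcal U\setminus\mathcal J$ has $x_K<1$, so $K\notin\cs$ and
$n_K=0$. Since $x_I\le x_*<1$, the parent of each $J\in\mathcal J$ lies in
$\mathcal U\setminus\mathcal J$. Hence $L_J\le2M$ by (C2). It follows that
\begin{align*}
|I|L_I&\le\sum_{K\in\mathcal U}|K|x_K+2M\sum_{J\in\mathcal J}|J|\\
&\le(1+2M)\sum_{K\in\mathcal U}|K|x_K\le(1+2M)e^{A(X_I+1)}|I|Y_I.
\end{align*}
This proves \eqref{LY}, which together with Step 2 gives (ii).
\end{proof}

\begin{proposition}\label{p-construct}
If $(Z,E)$ has a capacitary system, then Theorem \ref{t-main}{\rm(iv)} holds.
\end{proposition}

\begin{proof}
Since $L_\T<\infty$, the Blaschke product $B$ with zero sequence $Z$ exists, and
$$H(z):=\sum_{J\in\cd}\frac{x_J|J|}{1-\overline{z_J}z}$$
is analytic in $\dd$. We have $\re(1-\overline{z_J}z)\ge1-|z_J|=|J|$. So every
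term has nonnegative real part, and this real part is $\gs x_J$ when
$|1-\overline{z_J}z|\ls|J|$. Hence there is an absolute constant $c_0>0$ such that
\begin{equation}\label{reH}
\re H(z)\ge c_0X_{K'}\quad\text{if }z\in W(I),\ I\subset K\text{ and }K'\approx K.
\end{equation}
With $A$ as in Lemma \ref{l-seq}, define
$$f:=B\exp\left(-\frac{A+1}{c_0}H\right).$$
Then $|f|\le1$ and the zero sequence of $f$ is $Z$. By \eqref{reH}, $f$ has radial
limit $0$ wherever $\sum_{J\ni\xi}x_J=\infty$. Since $c_J\ge\ca_J(\emptyset,E)$,
Lemma \ref{l-tree}(ii) shows that this happens quasi-everywhere on $E$.

It remains to estimate $f'$. We have
$|B'(z)|\le\sum_{w\in Z}(1-|w|^2)/|1-\overline wz|^2$, and
$|1-\overline wz|\sim|1-\overline{z_J}z|$ for $w\in W(J)$. Thus
$$|f'(z)|\ls e^{-(A+1)\re H(z)/c_0}\sum_{J\in\cd}
\frac{(n_J+x_J)|J|}{|1-\overline{z_J}z|^2}.$$
Let $z\in W(I)$. Assign to each $J$ the smallest arc $K\supset I$ such that
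$J\subset K'$ for some $K'\approx K$. Then $|1-\overline{z_J}z|\gs|K|$. Indeed,
either $K=I$, or $|J|=|K|$, or $J$ is separated from $I$ by an arc of length
$|K|/2$ on both sides. Using \eqref{reH}, we conclude that
$$|f'(z)|\ls\sum_{K\supset I}\frac{\omega_K}{|K|},\quad\text{where}\quad
\omega_K:=\sum_{K'\approx K}e^{-(A+1)X_{K'}}L_{K'}.$$
Equivalently,
$$(1-|z|)^{1-s}|f'(z)|\ls\sum_{K\supset I}
\left(\frac{|I|}{|K|}\right)^{1-s}|K|^{-s}\omega_K.$$
Along each radius, the right-hand side is a convolution with a geometrically
decreasing sequence. Hence $\|Rf\|_{L^p(\T)}\ls\|\omega\|_q$ for every
$q\in(0,\infty]$.

For $q<\infty$, choose $r\in(0,\min\{p,q\})$ and note that
$\chi_K\ls(\mathcal M\chi_{K'})^{1/r}$ when $K'\approx K$. By the Fefferman-Stein
theorem \cite{fs71}, $\mathcal M$ is bounded on $L^{p/r}(\ell^{q/r})$. Therefore
Lemma \ref{l-seq}(ii) gives $\|\omega\|_q<\infty$. The case $q=\infty$ follows by
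monotonicity, and the proposition is proved.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{t-main}]
Assume (i), let $f$ be as in Definition \ref{d-zero}, and let $\cs_f$ be as in
Lemma \ref{l-capest}. By Lemma \ref{l-local}(ii), $\cz\subset\cs_f$. By Lemmas
\ref{l-capest} and \ref{l-super},
\begin{equation}\label{final}
\frac1{|I|}\sum_{J\subset I}|J|[\ca_J(\cs_f,E)]^{1/(p-1)}
\ls\log(e+\Theta(z_I))\quad\text{for all }I\in\cd.
\end{equation}
Since $f\in H^p(\dd)$, the sequence $Z$ satisfies the Blaschke condition. So
$L_\T(\cs_f)<\infty$. If $I\notin\cs_f$, then \eqref{green}, \eqref{jensen} and
Lemma \ref{l-local}(ii) give
$$\frac1{|I|}\sum_{J\subset I}|J|n_J\ls u(z_I)-\log|f(z_I)|\le\log2.$$
With \eqref{final}, this shows that $L_I(\cs_f)\le M_0$ for all $I\notin\cs_f$,
where $M_0$ depends only on $s$ and $p$. Thus (ii) holds. If $M\ge M_0$, then
monotonicity and induction give $\cs_M^k\subset\cs_f$ for all $k$, so (iii) holds
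too.

If (ii) holds, then $\cs$ and $c_I:=\ca_I(\cs,E)$ form a capacitary system, by
Lemma \ref{l-tree}(i).

If (iii) holds, note that the families $\cs_M^k$ increase with $k$. Let
$\cs:=\bigcup_k\cs_M^k$ and $c_I:=\lim_k\ca_I(\cs_M^k,E)$. Then (C1) follows from
Lemma \ref{l-tree}(i) and the continuity of $\Phi$. By monotone convergence,
$L_I=\lim_kL_I(\cs_M^k)$. This limit is finite for $I=\T$ and at most $M$ for
$I\notin\cs$. So we again have a capacitary system.

In both cases Proposition \ref{p-construct} gives (iv). Finally, (iv) clearly
implies (i), and Theorem \ref{t-main} is proved.
\end{proof}

\section{A recursive characterization for Dirichlet spaces}\label{s3}

In this section, $p=q=2$ and $s\in(0,1/2]$, so that $2^{1-\beta}=4^s$ and
$\Phi(t)=t/(1+t)$. We show that the capacities and the packing sums of Section
\ref{s2} can then be replaced by a single number for each arc.

For $k\ge0$, put $v_I^k:=\ca_I(\emptyset,E)$ when $|I|=2^{-k}$. Note that this is
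$0$ if $E=\emptyset$. For $|I|>2^{-k}$, define $v_I^k$ by
\begin{equation}\label{rec}
1+v_I^k=2^{n_I}\sqrt{\left(1+4^sv^k_{I_+}\right)\left(1+4^sv^k_{I_-}\right)}.
\end{equation}

\begin{theorem}\label{t-rec}
Let $s\in(0,1/2]$. Then $(Z,E)$ is a zero pair for $D_s$ if and only if
$\sup_kv_\T^k<\infty$. In particular, $Z$ is the zero sequence of a function in
$D_s$ if and only if the recursion \eqref{rec}, started from the value $0$, stays
bounded at the root.
\end{theorem}

\begin{remark}
Let $s=1/2$. For small values and $n_I=0$, the recursion reads
$v_I=v_{I_+}+v_{I_-}-\frac12(v_{I_+}-v_{I_-})^2+\cdots$. So a single zero in the
$j$-th generation contributes about $2/j$ at the root, which is the size of a term
of the Shapiro-Shields series. For large values, $\log v_I$ is the mean of
$\log v_{I_\pm}$ plus about $(n_I+1)\log2$. This produces the Blaschke sum and the
sum of lengths in Remark \ref{r-main}(iii).
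\end{remark}

\begin{proof}[Proof of Theorem \ref{t-rec}]
For $a,b\ge0$ and $t:=2^{-\beta}(a+b)$, we have
\begin{equation}\label{supersol}
\sqrt{(1+4^sa)(1+4^sb)}-1\ge\sqrt{1+2t}-1\ge\frac t{1+t}=\Phi(t).
\end{equation}
By this and Lemma \ref{l-tree}(i), $v_I^k$ increases with $k$. Let
$v_I\in[0,\infty]$ be its limit. Then $v_I\ge\ca_I(\emptyset,E)$, and
$\{v_I\}_{I\in\cd}$ satisfies \eqref{rec} for all $I$.

\emph{Step 1)} Assume that $v_\T<\infty$. Then all $v_I$ are finite. Let
$\cs:=\{I:\ v_I\ge1\}$, which contains $\cz$, and let
$\cs_k:=\{I\in\cs:\ |I|>2^{-k}\}$. By \eqref{supersol}, Lemma \ref{l-tree}(i) and
upward induction from the $k$-th generation, $\ca_I(\cs_k,E)\le v_I$ for all $I$.
So the numbers $c_I:=\lim_k\ca_I(\cs_k,E)$ satisfy (C1) and
$c_I\le\min\{1,v_I\}$.

Let $\ell_I:=\log(1+v_I)$ and $\kappa(v):=\log\frac{1+4^sv}{1+v}\sim\min\{1,v\}$.
Taking logarithms in \eqref{rec}, we get
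$$|I|\ell_I=|I|n_I\log2+\sum_\pm|I_\pm|\left[\ell_{I_\pm}+\kappa(v_{I_\pm})\right].$$
All terms are nonnegative, so iteration gives
$$\log2\sum_{J\subset I}|J|n_J+\sum_{J\subsetneq I}|J|\kappa(v_J)\le|I|\ell_I.$$
Hence $L_I\ls1+\ell_I$, and (C2) holds. By Proposition \ref{p-construct}, $(Z,E)$
is a zero pair, and the function can be chosen with zero sequence exactly $Z$.

\emph{Step 2)} Assume that $(Z,E)$ is a zero pair. By the proof of Theorem
\ref{t-main}, it has a capacitary system. With the notation of Lemma \ref{l-seq},
let
$$\Lambda:=2(A+1),\quad h_I:=\Lambda(X_I+L_I),\quad
\delta_I:=\tfrac12(h_{I_+}-h_{I_-}).$$
Since $L_I=n_I+x_I+\frac12(L_{I_+}+L_{I_-})$ and $X_{I_\pm}=X_I+x_I$, we have
$$h_{I_\pm}=h_I-\Lambda n_I\pm\delta_I\quad\text{and}\quad
|\delta_I|\le\Lambda(L_I-n_I).$$
We apply $\sqrt{ab}\le\frac12(e^{-\delta_I}a+e^{\delta_I}b)$ in \eqref{rec} and use
$2^{n_I}\le e^{\Lambda n_I}$. For $w_I:=|I|^\beta e^{-h_I}v_I^k$ and $|I|>2^{-k}$,
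this gives
\begin{equation}\label{w}
w_I\le w_{I_+}+w_{I_-}+|I|^\beta e^{-h_I}\left(2^{n_I}\cosh\delta_I-1\right).
\end{equation}
Moreover,
$$e^{-\Lambda L_I}\left(2^{n_I}\cosh\delta_I-1\right)\le\Lambda^2L_I^2.$$
Indeed, for $n_I\ge1$ the left-hand side is at most $1$ and $L_I\ge1$, while for
$n_I=0$ we use $\cosh\delta-1\le\delta^2e^{|\delta|}$.

On the $k$-th generation we have $w_J\le\nu_J$, so these $w_J$ add up to at most
$1$ by Lemma \ref{l-seq}(i). Summing \eqref{w}, we obtain
$$e^{-\Lambda L_\T}v_\T^k=w_\T\le1+\Lambda^2\sum_{I\in\cd}|I|^\beta
\left[e^{-(A+1)X_I}L_I\right]^2.$$
The right-hand side does not depend on $k$, and it is finite by Lemma
\ref{l-seq}(ii) with $\rho=2$. This proves Theorem \ref{t-rec}.
\end{proof}

\section{An example}\label{s4}

In this section, we work in the classical Dirichlet space, so $p=2$ and $\beta=0$.
By Theorem \ref{t-main}, a set $E$ with
$\sum_{J\in\cd}|J|\ca_J(\emptyset,E)=\infty$ is a set of uniqueness. This test by
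local capacities, which is in the spirit of \cite{c52a,mh73}, is the step $k=0$ of
Theorem \ref{t-main}(iii). We show that its converse fails.

\begin{proposition}\label{p-example}
There exists a closed set of uniqueness $E$ for $D_{1/2}$ such that
$\sum_{J\in\cd}|J|\ca_J(\emptyset,E)<\infty$.
\end{proposition}

\begin{proof}
For $k\ge1$, let $A_k:=\{e^{2\pi it}:\ 2^{-k}\le t<2^{1-k}\}$, and divide $A_k$
into $2^{2^k}$ equal arcs. Enumerate all these arcs as $\{I_j\}_{j\ge1}$. They are
disjoint and accumulate only at the point $1$.

We first check that $Z_0:=\{z_{I_j}\}_{j\ge1}$ is not a zero sequence. For the pair
$(Z_0,\emptyset)$, the limits $v_I$ of Section \ref{s3} satisfy $v_{I_j}\ge1$ and
$v_I\ge2\min\{v_{I_+},v_{I_-}\}$. So $v_{A_k}\ge2^{2^k}$. Since $\log(1+v_I)$ is at
least the mean of $\log(1+v_{I_\pm})$, we get
$$\log(1+v_\T)\ge\sum_{k\ge1}|A_k|\,2^k\log2=\infty.$$
By Theorem \ref{t-rec}, $(Z_0,\emptyset)$ is not a zero pair. This remains so after
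finitely many points are removed, because polynomials multiply $D_{1/2}$ into
itself.

Choose $N_j\ge1$ with $N_j\to\infty$ and $\sum_jN_j|I_j|<\infty$. Choose
$J_j\subset I_j$ with $|J_j|=2^{-l_j}$ and $l_j\ge j^2$, and let
$d_j:=\lceil N_j|I_j|/|J_j|\rceil$. Let $E_j$ be obtained by placing, in each
dyadic subarc of $J_j$ of length $2^{-d_j}|J_j|$, the affine copy of the Cantor set
$$\left\{\sum_{i\ge1}\epsilon_i4^{-i}:\ \epsilon_i\in\{0,1\}\right\}\subset[0,1).$$
This Cantor set has positive Hausdorff dimension, and hence positive capacity. It
meets $O(2^{k/2})$ dyadic intervals of length $2^{-k}$. Since
$\Phi(2c)\ge\min\{c,1/2\}$, we have $\ca_J(\emptyset,E_j)\gs1$ for all
$J\subset J_j$ with $|J|\ge2^{-d_j}|J_j|$. Therefore
\begin{equation}\label{ex}
\sum_{J\subset J_j}|J|\ca_J(\emptyset,E_j)\sim d_j|J_j|\sim N_j|I_j|.
\end{equation}
If $J\supset J_j$ and $|J|=2^{-l}$, then a sequence which is constant on the chain
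from $J$ to $J_j$ gives $\ca_J(\emptyset,E_j)\le1/(l_j-l+1)$. These arcs thus
contribute $O(1/l_j)$.

The set $E:=\{1\}\cup\bigcup_jE_j$ is closed. A point is null, and the capacity is
countably subadditive, as one sees by taking suprema of admissible sequences. Hence
$$\sum_{J\in\cd}|J|\ca_J(\emptyset,E)\ls\sum_{j\ge1}\left(N_j|I_j|+j^{-2}\right)
<\infty.$$

Suppose that $(\emptyset,E)$ is a zero pair, and let $\cs$ be as in Theorem
\ref{t-main}(ii). By \eqref{ex}, $L_{I_j}(\cs)\gs N_j$, so there is $j_0$ such that
$I_j\in\cs$ for all $j\ge j_0$. The counting numbers of $\{z_{I_j}\}_{j\ge j_0}$
then satisfy $n_J\le\ca_J(\cs,E)$. So the same family $\cs$ satisfies Theorem
\ref{t-main}(ii) for the pair $(\{z_{I_j}\}_{j\ge j_0},\emptyset)$, which is not a
zero pair. This contradiction shows that $E$ is a set of uniqueness.
\end{proof}

\end{document}
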